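\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\w}{\wedge}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Homogeneous spaces locally modelling a compact manifold up to branching}
\author{Claude}
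\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which homogeneous spaces $G/H$ locally model a compact manifold when branching in codimension two is allowed.
The answer covers every real algebraic group $G$ if $H$ is reductive, and every $H$ with finitely many components if $G$ is defined over a number field.
There are exactly two obstructions: the known one from relative Lie algebra cohomology, and an arithmetic one.
The latter is new for unbranched manifolds too: if $H$ is reductive and $G/H$ has an invariant volume form and models a compact manifold, then $G$ is defined over a number field.
\end{abstract}

\section{Introduction}

A manifold is locally modelled on a homogeneous space $G/H$ if it has an atlas with values in $G/H$ whose transition maps come from $G$.
Quotients of $G/H$ by discrete subgroups acting freely and properly, called Clifford--Klein forms, are the basic examples.
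The following question belongs to the programme begun by Kobayashi \cite{Kob89}.

\begin{prob}\label{prob}
For which $G/H$ is there a compact manifold locally modelled on $G/H$?
\end{prob}

For Clifford--Klein forms of spaces of reductive type, strong nonexistence theorems are now available \cite{KT,KMT}.
Their proofs use a proper action on $G/H$, which a locally modelled manifold is not known to provide.
Beyond special geometries \cite{Kli96} and spaces with a large centralizer \cite{LMZ95}, the main tool for Problem~\ref{prob} is the cohomological method of Kobayashi--Ono \cite{KO90} and Benoist--Labourie \cite{BL92}.
Morita \cite{Mor} extended it to arbitrary Lie groups, in the following form.
Suppose that $H$ has finitely many components, let $K_H$ be a maximal compact subgroup of $H$, and put $N=\dim G/H$.
If there is a nonzero $\Phi\in(\Lambda^N(\g/\h)^\ast)^\h$ whose class in $H^N(\g,\fk_H;\R)$ vanishes, then $G/H$ models no compact manifold.

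We prove a converse.
Call a compact $N$-manifold a \emph{branched manifold locally modelled on $G/H$} if it has an atlas as above whose charts are only required to be branched coverings, that is, locally Lipschitz open maps with discrete fibres.
Away from a closed set of codimension at least two, such a manifold is locally modelled on $G/H$ in the usual sense.

Throughout, compact manifolds have no boundary, and German letters denote Lie algebras.
A \emph{real algebraic group} is the identity component of the group of real points of a connected linear algebraic $\R$-group.
It is \emph{defined over a number field} if this algebraic group is $\R$-isomorphic to one defined over $F=\overline{\Q}\cap\R$.
All reductive groups are.
A subgroup is \emph{reductive} if it is open in the real points of a reductive algebraic subgroup.

\begin{thm}\label{thm:main}
Let $G$ be a real algebraic group and $H$ a closed subgroup with finitely many connected components, of codimension $N\geq2$.
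Assume that $G$ is defined over a number field or that $H$ is reductive.
Then there is a compact branched manifold locally modelled on $G/H$ if and only if one of the following holds.

\textup{(1)} $(\Lambda^N(\g/\h)^\ast)^\h=0$.

\textup{(2)} There is $\Phi\in(\Lambda^N(\g/\h)^\ast)^\h$ with $[\Phi]\neq0$ in $H^N(\g,\fk_H;\R)$, and $G$ is defined over a number field.
\end{thm}

The last condition in (2) is a new obstruction for Problem~\ref{prob} itself.

\begin{cor}\label{cor:arith}
Let $G$ be a real algebraic group and $H$ a reductive subgroup of codimension at least two such that $G/H$ has an invariant volume form.
If a compact manifold is locally modelled on $G/H$, then $G$ is defined over a number field.
\end{cor}

No completeness is assumed here.
Sections 6 and 7 give applications.
For instance, compact branched pseudo-Riemannian manifolds of signature $(p,q)$ and nonzero constant curvature exist exactly when $pq$ is even.

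Theorem~\ref{thm:main} solves the branched version of Problem~\ref{prob}, not the unbranched one: the branching cannot always be removed (Remark~\ref{rem:dS}).
It shows that any further obstruction in this range must detect a subset of codimension two.

\section{Preliminaries}

Let $G$ be a connected Lie group, $H$ a closed subgroup with finitely many components, and $X=G/H$.

A \emph{weak structure} on a smooth manifold $M$, of any dimension, consists of an open cover $(U_i)$, locally Lipschitz maps $\phi_i\colon U_i\to X$, and a locally constant cocycle $g_{ij}\colon U_i\cap U_j\to G$ with $\phi_i=g_{ij}\phi_j$.
Equivalently, it is a flat principal $G$-bundle with a locally Lipschitz section of the associated $X$-bundle.
Weak structures pull back under Lipschitz maps.

A weak structure is \emph{branched} if $\dim M=N$ and each $\phi_i$ is open and has discrete fibres.
We use two facts about such maps \cite{Vai66}.
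They are local homeomorphisms outside a closed set of dimension at most $N-2$.
On a connected oriented domain they are either sense-preserving or sense-reversing.

Let $H_0$ be the identity component of $H$.
A branched structure modelled on $G/H_0$ gives one modelled on $G/H$.
Conversely, a branched structure modelled on $G/H$ lifts, on a finite cover, to one modelled on $G/H_0$.
So we assume in Sections 2--4 that $H$ is connected, and we fix an orientation of $X$.

Suppose that $\Phi\in(\Lambda^N(\g/\h)^\ast)^\h$ is nonzero, and view it as a positive invariant volume form on $X$.
The forms $\phi_i^\ast\Phi$ patch to a form $\eta(\Phi)$ on $M$.
If $M$ is a compact oriented $N$-manifold, put
\[
\vol(M)=\int_M\eta(\Phi).
\]
By Stokes' theorem this depends only on the flat bundle and the homotopy class of the section.
In particular, the section can be made smooth without changing $\vol(M)$.

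\begin{lem}\label{lem:nec}
Assume that $\Phi$ exists.

\textup{(1)} If there is a compact branched manifold locally modelled on $X$, there is a connected oriented one with $\vol(M)>0$.

\textup{(2)} If a weak structure on a compact oriented $N$-manifold has nonzero volume, then $[\Phi]\neq0$ in $H^N(\g,\fk_H;\R)$.
\end{lem}

\begin{proof}
(1) Pass to a component of the orientation cover, and orient it so that the charts are sense-preserving.
Their Jacobians are then nonnegative almost everywhere.
They do not vanish almost everywhere, by the area formula, since the charts have open images.

(2) This is the argument of \cite{Mor}.
As $H/K_H$ is contractible, the section lifts to the associated $G/K_H$-bundle.
An invariant primitive of $\Phi$ on $G/K_H$ would therefore give a primitive of $\eta(\Phi)$.
\end{proof}

We also need $\eta$ with coefficients.
Given a smooth weak structure, pull back the bundle $G\to G/H$ and the Maurer--Cartan form of $G$.
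This gives a principal $H$-bundle $\mathcal P\to M$ and an $H$-equivariant $\g$-valued $1$-form $\omega$ on $\mathcal P$.
The form $\omega$ is the identity on vertical vectors, identified with $\h$, and satisfies $d\omega+\frac12[\omega,\omega]=0$.
For a finite-dimensional $G$-module $V$, it defines a flat connection on $\mathcal P\times_HV$.
The map $c\mapsto c(\omega,\dots,\omega)$ is a multiplicative chain map
\[
\eta\colon C^p(\g,\h;V)=(\Lambda^p(\g/\h)^\ast\otimes V)^\h\longrightarrow\Omega^p(M;\mathcal P\times_HV).
\]

\begin{lem}\label{lem:inj}
Suppose that $\Phi$ exists, that $M$ is a compact oriented $N$-manifold with $\vol(M)\neq0$, and that $\g$ and $V$ are semisimple $\h$-modules.
Then $\eta$ is injective on $H^p(\g,\h;V)$.
\end{lem}

\begin{proof}
By semisimplicity, the product
\[
C^p(\g,\h;V)\times C^{N-p}(\g,\h;V^\ast)\to C^N(\g,\h;\R)=\R\Phi
\]
is a perfect pairing.
Since $\vol(M)\neq0$, the form $\Phi$ is not exact, so $d=0$ on $C^{N-1}(\g,\h;\R)$.
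By the Leibniz rule the two complexes are dual to each other.
Hence, if $c$ is closed and not exact, there is a closed $c'$ with $c\w c'=\Phi$.
Then $\int_M\eta(c)\w\eta(c')\neq0$, so $\eta(c)$ is not exact.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The proof rests on three propositions.
The first holds for all connected Lie groups.

\begin{prop}\label{prop:surgery}
Let $N\geq 2$, and let $M$ be a compact connected oriented $N$-manifold with a weak structure.
Assume either that $X$ has no invariant volume form, or that it has one and $\vol(M)>0$.
Then, for some $k\geq0$, there is a branched manifold locally modelled on $X$ which is homeomorphic to the connected sum of $M$ and $k$ copies of $S^1\times S^{N-1}$.
\end{prop}

\begin{prop}\label{prop:cycle}
Let $G$ be a real algebraic group defined over a number field.
If $[\Phi]\neq0$ in $H^N(\g,\fk_H;\R)$, then some compact connected oriented $N$-manifold has a weak structure of positive volume.
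\end{prop}

\begin{prop}\label{prop:field}
Let $G$ be a real algebraic group and $H$ a reductive subgroup, and assume that $\Phi$ exists.
If some compact connected oriented $N$-manifold has a weak structure of nonzero volume, then $G$ is defined over a number field.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (1), apply Proposition~\ref{prop:surgery} to $S^N$ with a constant map to $X$.
In case (2), apply it to the manifold given by Proposition~\ref{prop:cycle}.
Conversely, suppose that a compact branched manifold exists and that (1) fails.
Then (2) follows from Lemma~\ref{lem:nec} and Proposition~\ref{prop:field}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surgery}]
We cut up the part of $M$ on which the charts reverse orientation, and cancel it against pieces of the rest.

\emph{Step 1: general position.}
Let $E\to M$ be the flat $X$-bundle, and take the section $s$ to be smooth.
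The manifold $E$ has a tautological weak structure whose charts are submersions.
Their fibres form a foliation of codimension $N$.
Choose a smooth triangulation of $E$ in which $s(M)$ is a subcomplex.
By Thurston's jiggling lemma \cite[\S5]{Thu74}, after a subdivision and a small perturbation of the triangulation, all $N$-simplices of this subcomplex are transverse to the foliation.

Pull back the weak structure of $E$ by the perturbed map $M\to E$.
This map is homotopic to $s$, so the volume, when defined, is unchanged.
After subdividing again, we are in the following situation.
The manifold $M$ is smoothly triangulated, and on each closed $N$-simplex $\Delta$ the weak structure is given by a smooth embedding $\phi_\Delta\colon\Delta\to X$.

Identify each $\Delta$ with a Euclidean simplex, and extend $\phi_\Delta$ to an embedding of a neighbourhood of $\Delta$ in $\R^N$.
Call $\Delta$ positive or negative according as $\phi_\Delta$ preserves or reverses orientation.
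If all simplices have the same sign, we orient $M$ so that they are positive and go to Step 4.
Otherwise, let $P$ be the union of the interiors of the positive simplices, and $Q$ the disjoint union of the negative simplices.

\emph{Step 2: packing.}
A \emph{piece} is an $N$-dimensional convex polytope $\tau$ in a negative simplex $\Delta$.
A \emph{placement} of $\tau$ is a map
\[
j=\phi_{\Delta'}^{-1}\circ g\circ\phi_\Delta\colon\tau\to\Int\Delta',
\]
where $g\in G$ and $\Delta'$ is positive.
We claim that $Q$ can be cut into finitely many pieces, with disjoint interiors, that have placements with pairwise disjoint images.

The union of the sets $\phi_\Delta(\Delta)$ is compact.
So any of its points can be moved to any other by an element of a fixed compact subset of $G$.
Hence there is $\lambda>0$ with the following property for all small $\delta$.
\begin{quote}
$(\ast)$ If $\sigma$ is a subset of diameter at most $\delta$ in any $N$-simplex $\Delta$, and $D$ is a ball of radius $\lambda\delta$ in the interior of a positive simplex $\Delta'$, then $g\phi_\Delta(\sigma)\subset\phi_{\Delta'}(D)$ for some $g\in G$.
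\end{quote}
Write $m$ for Euclidean measure.
Let $R$ be a finite union of pieces with disjoint interiors, and cut each of them along a grid of cubes of diameter $\delta$.
As $\delta\to0$, this produces $(c_1m(R)+o(1))\delta^{-N}$ pieces, all but $o(\delta^{-N})$ of which are full cubes.
An open set $P'\subset P$ contains at least $(c_2m(P')-o(1))\delta^{-N}$ disjoint closed balls of radius $\lambda\delta$.
The constants $c_1,c_2>0$ do not depend on $R$ or $P'$.

Suppose first that $\Phi$ exists.
Let $|\cdot|$ be the measure defined on the simplices by the $\phi_\Delta^\ast\Phi$.
It is comparable to $m$, and placements preserve it.
By $(\ast)$ and the two counts, there is $c\in(0,1)$, independent of $R$ and $P'$, with these properties:
\begin{itemize}
\item[(a)] if $|R|<c|P'|$, then all of $R$ can be cut into pieces and placed disjointly in $P'$;
\item[(b)] if $|R|\leq|P'|$, then $R$ can be cut into pieces so that some of them, of total measure at least $c|R|$, can be placed disjointly in $P'$.
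\end{itemize}
Start with $R_0=Q$ and $P_0=P$, and apply (b) repeatedly.
Let $R_n$ be the union of the pieces not yet placed after $n$ steps, and $P_n$ the open subset of $P$ not yet occupied.
Then $|P_n|-|R_n|=\vol(M)>0$, while $|R_n|\leq(1-c)^n|Q|$.
For large $n$, (a) finishes the packing.

Now suppose that $\Phi$ does not exist.
Then $H$ has an element whose determinant on $\g/\h$ lies in $(0,1)$.
Fix a point $p$ interior to a positive simplex $\Delta'$, and $\varepsilon>0$.
For each point $x$ of a negative simplex $\Delta$, there is $g\in G$ such that $j_x=\phi_{\Delta'}^{-1}g\phi_\Delta$ sends $x$ to $p$ and its derivative $A_x$ at $x$ satisfies $|\det A_x|<\varepsilon$.
On a neighbourhood of $x$, the map $j_x$ takes values in $\Delta'$ and is $2$-Lipschitz for the norm $v\mapsto\|A_xv\|$.

Cut $Q$ into finitely many pieces, each contained in one such neighbourhood.
Cut each of these along a grid of cubes of diameter $\delta/2$ for the corresponding norm.
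This gives at most $(2^Nc_1\varepsilon\, m(Q)+o(1))\delta^{-N}$ pieces, each having a placement of diameter at most $\delta$.
Choose $\varepsilon$ with $2^Nc_1\varepsilon\, m(Q)<c_2m(P)$.
For small $\delta$, property $(\ast)$ then moves these placements into disjoint balls of $P$.
The claim is proved.

\emph{Step 3: surgery.}
Let $\tau_1,\dots,\tau_k$ be the pieces and $j_a=\phi_{\Delta'_a}^{-1}g_a\phi_{\Delta_a}$ their placements.
Each $j_a$ extends to a neighbourhood of $\tau_a$ in $\R^N$.
Choose smooth convex bodies $B_a^\pm\subset\R^N$ with
\[
B_a^-\subset\Int\tau_a,\qquad\tau_a\subset\Int B_a^+,
\]
such that the sets $j_a(B_a^+)$ are defined, pairwise disjoint and contained in $P$.

Using rays from an interior point of $B_a^-$, define
\[
r_a\colon\tau_a\setminus\Int B_a^-\longrightarrow B_a^+\setminus\Int\tau_a
\]
to be affine on each ray, to fix $\partial\tau_a$, and to send $\partial B_a^-$ to $\partial B_a^+$.
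It is bi-Lipschitz and reverses orientation.
So does $j_a$, because $\Delta_a$ is negative and $\Delta_a'$ is positive.

Remove from $M$ the interiors of all the balls $B_a^-$ and $j_a(B_a^+)$, and glue $\partial B_a^-$ to $j_a(\partial B_a^+)$ by $j_ar_a$.
The result is an oriented smooth manifold $M'$, homeomorphic to the connected sum in the statement.

Keep the old weak structure outside the $\tau_a$.
On the shell $\tau_a\setminus\Int B_a^-$, replace $\phi_{\Delta_a}$ by $\phi_{\Delta_a}r_a$.
This does not change the map on $\partial\tau_a$.
The identity
\[
\phi_{\Delta_a'}\circ j_ar_a=g_a\circ\phi_{\Delta_a}r_a
\]
shows that the two sides of the $a$-th gluing sphere fit together, with transition element $g_a$.
We obtain a weak structure on $M'$.
Its charts are orientation-preserving embeddings on each shell and on what remains of each positive simplex.

\emph{Step 4: the structure is branched.}
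There are finitely many such regions, so the charts have discrete fibres.
Let $\Sigma$ be the union of the faces of codimension two of the positive simplices and of the pieces.
The charts are orientation-preserving local homeomorphisms off $\Sigma$.
This is clear inside a region, and along a gluing sphere it follows from the identity above.
At any other point outside $\Sigma$, exactly two regions meet along a facet.
Both are embedded preserving orientation, so they go to opposite sides of the image of that facet.

It remains to see that a chart $\phi$ is open.
Given $x$, choose a small closed ball $D$ around $x$ with $\phi(x)\notin\phi(\partial D)$.
Let $O$ be a connected neighbourhood of $\phi(x)$ that misses $\phi(\partial D)$.
The degree of $\phi|_D$ is constant on $O$.
At points outside the null set $\phi(\Sigma\cap D)$, it equals the number of preimages in $D$.
Some such point of $O$ has a preimage, since $\phi$ is a local homeomorphism at points arbitrarily close to $x$.
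So the degree is positive and $O\subset\phi(D)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
The group $G$ need not have a lattice.
We build instead a compact manifold on which $G$ acts preserving a volume.

Take a Levi decomposition $G=U\rtimes L$ defined over $F$.
We first find a number field $k\subset\R$ of definition and a torsion-free uniform lattice $\Gamma_0$ of $L$, consisting of $k$-points and preserving an $\mathcal O_k$-lattice $\Lambda\subset\fu(k)$.

Up to a finite kernel, $L$ is the product of a semisimple group, a split torus and a compact torus.
By Borel \cite{Bor63}, the simply connected algebraic cover of the semisimple part is $\R$-isomorphic to a group over a real number field whose integral points form a uniform lattice.
The isomorphism can be chosen over $F$, because $F$ is real closed.
This arithmetic group preserves a lattice in every representation defined over a number field.
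In the split torus, take the points at which a basis of characters has values in $(1+\sqrt2)^\Z$.
They act by units on the weight spaces in $\fu$.
For $k$ large enough, a torsion-free subgroup of finite index in the product of these two groups serves as $\Gamma_0$.

Write $k\otimes_\Q\R=\R\times k'$, the first factor being the given embedding of $k$.
Correspondingly, the group of $(k\otimes_\Q\R)$-points of $U$ is a product $U\times U'$.
The subgroup $\Gamma_U$ generated by $\exp\Lambda$ is a uniform lattice in $U\times U'$ \cite{Mal49}, and $\Gamma_0$ normalizes it.
The torsion-free group $\Gamma=\Gamma_U\rtimes\Gamma_0$ acts on $G\times U'=U\times L\times U'$ by
\[
(\delta,\gamma)\cdot(u,\ell,u')=(\delta\gamma u\gamma^{-1},\ \gamma\ell,\ \delta'\gamma u'\gamma^{-1}),
\]
where $\delta$ and $\delta'$ are the components in $U$ and $U'$ of an element of $\Gamma_U$.
On the factor $G$ this is left multiplication.

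The action is proper and free.
The quotient $Y$ is compact, being a nilmanifold bundle over $\Gamma_0\bs L$.
The group $G$ acts on $Y$ by right multiplication.
The measure $du\,d\ell\,du'$ is invariant under right multiplication, as $U$ and $L$ are unimodular.
It is also $\Gamma$-invariant, because conjugation by $\Gamma_0$ preserves a lattice in $U\times U'$.
So it induces a $G$-invariant probability measure on $Y$.

The compact manifold $W=Y/K_H$ has a weak structure, given by the projection $G/K_H\times U'\to G/H$.
For a form $\beta$ on $W$, pulled back to $Y$, put
\[
\overline\beta(Z_1,\dots,Z_p)=\int_Y\beta(Z_1^\#,\dots,Z_p^\#)\qquad(Z_i\in\g),
\]
where $Z^\#$ is the vector field generated by $Z$.
By invariance of the measure, $\overline\beta$ lies in $C^p(\g,\fk_H;\R)$, and $\int_YZ^\#f=0$ for every smooth function $f$.
The latter fact and the formula for the exterior derivative give $\overline{d\beta}=d\overline\beta$.
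Since $\overline{\eta(\Phi)}=\Phi$, the form $\eta(\Phi)$ is not exact on $W$.

By Thom \cite{Tho54}, $H_N(W;\R)$ is spanned by images of fundamental classes of compact oriented smooth manifolds.
So $\int_Mf^\ast\eta(\Phi)>0$ for some smooth map $f\colon M\to W$ with $M$ compact, connected and oriented.
Pull back the weak structure by $f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
We deform the group law of $G$ together with the holonomy, and show that the isomorphism class of $G$ cannot change.

Choose a Levi decomposition $G=U\rtimes L$ with $H\subset L$ \cite{Mos56}.
Reductive groups and their representations have the same classification over $F$ as over $\R$.
So we may fix $F$-structures on $L$ and on the $L$-module $\fu$.
The $L$-equivariant nilpotent Lie brackets $\nu$ on $\fu$ are then the real points of an $F$-variety.
Each of them defines a group $G_\nu=U_\nu\rtimes L$ on the fixed manifold $\fu\times L$, by the Baker--Campbell--Hausdorff formula.
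We have $G=G_{\nu_0}$ for some $\nu_0$.
Let $\mathcal A$ be the group of automorphisms of the $L$-module $\fu$.
It suffices to find an $F$-point in the $\mathcal A$-orbit of $\nu_0$.

Let $M$ carry a smooth weak structure of nonzero volume, with holonomy $\rho_0\colon\pi_1(M)\to G$.
As $\pi_1(M)$ is finitely presented, the pairs $(\nu,\rho)$ with $\rho\colon\pi_1(M)\to G_\nu$ form an open subset of the real points of an affine $F$-variety.
Let $Z$ be the smallest closed $F$-subvariety containing $z_0=(\nu_0,\rho_0)$.
By minimality, $z_0$ is a smooth point of $Z$, and the dimension of the orbit $\mathcal A\nu$ takes its maximal value on $Z$ at $z_0$.
So there is a neighbourhood $Z_0$ of $z_0$ in $Z(\R)$, diffeomorphic to a ball, on which this dimension is constant.
Since $F$ is real closed, every such neighbourhood contains $F$-points.

For $z=(\nu,\rho)\in Z_0$, the flat $G_\nu/H$-bundles with holonomy $\rho$ form a smooth fibre bundle over $M\times Z_0$.
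Our section over $M\times\{z_0\}$ extends to $M\times Z_0$.
The resulting principal $H$-bundle is isomorphic to $\mathcal P\times Z_0$.
Thus we get a smooth family of forms $\omega_z$ on $\mathcal P$, with values in the fixed $H$-module $\g=\fl\oplus\fu$, such that
\begin{equation}\label{eq:MC}
d\omega_z+\tfrac12\,b_z(\omega_z,\omega_z)=0.
\end{equation}
Here $b_z$ is the bracket of the Lie algebra $\g_z$ of $G_\nu$.
After shrinking $Z_0$, all these weak structures have nonzero volume.

Fix $z\in Z_0$, and denote by a dot the derivative along a tangent vector to $Z_0$ at $z$.
The cochain $\dot b$ equals $\dot\nu$ on $\fu\times\fu$ and vanishes if one argument is in $\fl$.
It is $L$-invariant, and closed by the Jacobi identity.
So it is a cocycle in $C^2(\g_z,\h;\g_z)$.
The form $\dot\omega$ is horizontal and $H$-equivariant, and differentiating \eqref{eq:MC} gives
\[
d\dot\omega+b_z(\omega_z,\dot\omega)=-\tfrac12\,\dot b(\omega_z,\omega_z).
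\]
This says that $\eta(\dot b)$ is exact.
By Lemma~\ref{lem:inj}, $\dot b$ is exact.
So there is a linear map $a\colon\g\to\g$ with
\begin{equation}\label{eq:cob}
\dot b(x,y)=b_z(ax,y)+b_z(x,ay)-a\,b_z(x,y).
\end{equation}

The Killing form $\kappa$ of $\g_z$ vanishes on $\fu\times\g$.
On $\fl$ it is the trace form of the $L$-module $\g$.
Hence it does not depend on $z$, and \eqref{eq:cob} yields
\[
\kappa(ax,y)+\kappa(x,ay)=\dot\kappa(x,y)=0.
\]
For $x\in\fu$, it follows that the $\fl$-component of $ax$ is in the kernel of that trace form.
As $L$ is a reductive algebraic group, this component acts trivially on $\g$.
Let $a'\colon\fu\to\fu$ be the $\fu$-component of $a|_\fu$.
Then \eqref{eq:cob} gives
\[
\dot\nu(x,y)=\nu(a'x,y)+\nu(x,a'y)-a'\nu(x,y)\qquad(x,y\in\fu).
\]
Both $\nu$ and $\dot\nu$ are $L$-invariant, so we may replace $a'$ by its projection to the $L$-invariants.
Thus $\dot\nu$ is tangent to the orbit $\mathcal A\nu$.

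The orbit dimension is constant on $Z_0$.
Along any smooth path in $Z_0$ we can therefore choose $a'$ smoothly.
Integrating the resulting linear differential equation in $\mathcal A$, we see that $\nu$ stays in one orbit.
Joining $z_0$ to an $F$-point of $Z_0$ completes the proof.
\end{proof}

\section{Equivalent form of Theorem~\ref{thm:main} (2)}

When $G$ is unimodular, $\Phi$ exists if and only if $H$ is unimodular.
The cohomological condition can then be tested on $H$.

\begin{prop}\label{prop:restr}
Let $G$ and $H$ be unimodular, and put $d=\dim H/K_H$.
Then $[\Phi]\neq0$ in $H^N(\g,\fk_H;\R)$ if and only if the restriction map
\[
H^d(\g,\fk_H;\R)\to H^d(\h,\fk_H;\R)\simeq\R
\]
is nonzero.
\end{prop}

\begin{proof}
Since $K_H$ is compact and connected, the cohomology of both pairs satisfies Poincar\'e duality, and nonzero forms of top degree are not exact.
So $[\Phi]\neq0$ if and only if $\Phi\w\alpha\neq0$ for some closed $\alpha\in C^d(\g,\fk_H;\R)$.
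This product is nonzero exactly when $\alpha$ restricts to a nonzero form on $\h/\fk_H$.
\end{proof}

\section{Relation with earlier results}

The two cases of \cite[Th.~1.2]{Mor} together apply exactly when $\Phi$ exists and $[\Phi]=0$ in $H^N(\g,\fk_H;\R)$.
For groups defined over a number field, Theorem~\ref{thm:main} is therefore the converse of that theorem in the branched category.
In particular, the semisimple symmetric spaces classified in \cite{Mor18} as subject to this obstruction are precisely those that model no compact branched manifold.

Existence theorems for branched structures are classical in dimension two, for translation structures \cite{Hau20} and for complex projective structures \cite{GKM00}.
The surgery in Proposition~\ref{prop:surgery} adapts Alexander's construction of branched coverings of the sphere \cite{Ale20}.
There a negative simplex is replaced by the complement of its image; here it is replaced by the complement of a copy of itself in $M$.
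The packing step is of a kind familiar from scissors congruence \cite{Sah79}.

For reductive $G$, Proposition~\ref{prop:cycle} follows from Borel's lattices and the usual averaging argument.
The duality in Lemma~\ref{lem:inj} goes back to \cite{KO90}, and to \cite{GH86} for affine manifolds.
Proposition~\ref{prop:field} follows the pattern by which rigidity implies algebraicity for lattices \cite{Wei60}, with the group law as the object being deformed.
For unipotent $G$ and trivial $H$, Corollary~\ref{cor:arith} is contained in Malcev's theorem \cite{Mal49}.

\section{Examples (1): nonreductive Lie groups}

\begin{ex}\label{ex:nil}
Let $G=U\rtimes L$ be a Levi decomposition of a real algebraic group, with $\dim U\geq2$ and $L$ preserving a volume form on $\fu$.
Then $G/L$ models a compact branched manifold if and only if $G$ is defined over a number field.
\end{ex}

\begin{proof}
The form $\Phi$ restricts to a volume form on the unimodular Lie algebra $\fu$, so it is not exact.
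Apply Theorem~\ref{thm:main}.
\end{proof}

The next family shows that the arithmetic obstruction is independent of the cohomological one.
Its isotropy group is noncompact and semisimple.

\begin{ex}
For $t\in\R\setminus\{0,1\}$, let $\fu_t$ have basis $x_1,y_1,\dots,x_4,y_4,z,w$ and nonzero brackets
\[
[x_1,y_1]=z,\quad[x_2,y_2]=w,\quad[x_3,y_3]=z+w,\quad[x_4,y_4]=z+tw.
\]
Let $H=SL(2,\R)^4$ act on the four planes $\langle x_i,y_i\rangle$, and put $G_t=U_t\rtimes H$.
\begin{itemize}
\item If $t$ is rational, $G_t/H$ has a compact Clifford--Klein form.
\item If $t$ is algebraic, it models a compact branched manifold.
\item If $t$ is transcendental, it models no compact manifold, branched or not.
\end{itemize}
\end{ex}

\begin{proof}
For rational $t$, take a lattice in $U_t$.
By Example~\ref{ex:nil}, it remains to see that $t$ is algebraic whenever $\fu_t$ has an $F$-form.
For a linear form $f$ on the centre, the alternating form $f\circ[\cdot,\cdot]$ on the abelianization has Pfaffian
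\[
f(z)\,f(w)\,f(z+w)\,f(z+tw).
\]
An $F$-form makes this binary quartic, up to a scalar, defined over $F$ in suitable coordinates.
The cross-ratio of its roots, and hence $t$, is then algebraic.
\end{proof}

\section{Examples (2): reductive Lie groups}

For reductive $G$ the arithmetic condition always holds, and the answer is a computation with Lie algebras.

\begin{ex}
Let $G$ be a semisimple real algebraic group and $H$ a connected real algebraic subgroup of codimension at least two.
Then $G/H$ models a compact branched manifold if and only if either $H$ is not unimodular, or $H$ is reductive and the map in Proposition~\ref{prop:restr} is nonzero.
\end{ex}

\begin{proof}
We must show that this map vanishes when $H$ is unimodular and has a nontrivial unipotent radical $U_H$.
By Borel--Tits \cite{BT71}, $H$ lies in a parabolic subgroup whose unipotent radical contains $U_H$.
Write its Lie algebra as $\fp=\fl\oplus\fn$, with $\fk_H\subset\fl$.
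Choose a central element of $\fl$ with positive eigenvalues on $\fn$.
It acts on $C^\ast(\fp,\fk_H;\R)$, and trivially on cohomology by Cartan's formula.
Hence every class is represented by a cochain of weight zero, that is, by one pulled back from $\fp/\fn$.
The restriction of such a cochain to $\h$ is killed by contraction with $\fu_H$.
In degree $d$ it is therefore zero.
\end{proof}

\begin{ex}\label{ex:red}
Compact branched manifolds are locally modelled on the following spaces, in every dimension at least two.

\textup{(1)} $G/H$, where $G$ and $H$ are reductive and $\rank H=\rank K_H$ (complex ranks).

\textup{(2)} $SL(n,\R)/SL(m,\R)$, for all $n>m\geq2$.
\end{ex}

\begin{proof}
We use Proposition~\ref{prop:restr}.

(1) The Euler form of the homogeneous bundle $G\times_{K_H}(\h/\fk_H)$ over $G/K_H$ is a closed invariant $d$-form.
It restricts to the Euler form of $H/K_H$.
This is nonzero, since the compact dual of $H/K_H$ has nonzero Euler characteristic.

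(2) The algebra $H^\ast(\mathfrak{sl}(m,\R),\mathfrak{so}(m);\R)$ is generated by the alternating trace forms of degrees $5,9,\dots$ on symmetric matrices and, for even $m$, by the Euler class.
The trace forms extend to closed invariant forms on $SL(n,\R)/SO(n)$.
The Euler class extends by Chern--Weil theory.
So the restriction map is onto.
\end{proof}

None of the spaces in (2) has a compact Clifford--Klein form \cite{KT,KMT}.

\begin{ex}
Let $G$ be a semisimple real algebraic group with a compact Cartan subgroup.
A nonzero adjoint orbit of $G$ models a compact branched manifold if and only if it is elliptic.
\end{ex}

\begin{proof}
The stabilizer of an elliptic element is reductive and contains a compact Cartan subgroup, so Example~\ref{ex:red}~(1) applies.
For all other orbits, \cite[Prop.~5.3 and Ex.~7.2]{Mor} and their proofs show that $[\Phi]=0$.
\end{proof}

\begin{ex}\label{ex:spaceform}
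Let $p,q\geq1$.
The space form $SO_0(p,q+1)/SO_0(p,q)$ models a compact branched manifold if and only if $pq$ is even.
\end{ex}

\begin{proof}
If $pq$ is even, then $SO(p)\times SO(q)$ has the same rank as $SO_0(p,q)$.
If $p$ and $q$ are odd, we use Kulkarni's argument \cite{Kul81}.
The Euler form of the tangent bundle is a nonzero multiple of $\Phi$.
On $G/K_H$ this bundle splits into two homogeneous bundles of odd rank, so $[\Phi]=0$.
\end{proof}

\begin{rem}\label{rem:dS}
Up to the sign of the metric, the case $p=1$ is de Sitter space.
Thus compact branched de Sitter manifolds exist in every odd dimension at least three.
Unbranched ones do not, by the theorems of Klingler \cite{Kli96} and Calabi--Markus \cite{CM62}.
\end{rem}

\end{document}
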